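\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\OA}{\mathcal O_A}
\newcommand{\OB}{\mathcal O_B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Quasi-isometries of full groups]{Quasi-isometries of full groups of one-sided topological Markov shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_A$ be the continuous full group of an irreducible one-sided topological Markov shift $(X_A,\sigma_A)$. The abstract group $\Gamma_A$ is known to remember the sign of $\det(I-A)$, whereas the Cuntz--Krieger algebra $\mathcal O_A$ does not. We prove that the word metric does not remember it either: if $\mathcal O_A$ and $\mathcal O_B$ are stably isomorphic, then $\Gamma_A$ and $\Gamma_B$ are bi-Lipschitz equivalent. More precisely, there is a spatial quasi-isometry between $\Gamma_A$ and $\Gamma_B$ if and only if the kernels of $I-A$ and $I-B$ modulo $p$ have the same dimension for every prime $p$.
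\end{abstract}

\maketitle

\section{Introduction}

Giordano, Putnam and Skau showed that the full groups of a Cantor minimal system determine its orbit structure (\cite{GPS}). Matsumoto proved the corresponding theorem for one-sided topological Markov shifts (\cite{MaFull}). Let $A$ be an irreducible square matrix with nonnegative integer entries which is not a permutation matrix, and let $(X_A,\sigma_A)$ be its one-sided shift. The continuous full group $\Gamma_A$ consists of the homeomorphisms of $X_A$ which locally replace one finite prefix by another. By Matsumoto's theorem, every isomorphism $\Gamma_A\to\Gamma_B$ is implemented by a homeomorphism $X_A\to X_B$, so that $\Gamma_A$ is a complete invariant of continuous orbit equivalence.

Under a hypothesis on the signs of determinants, Matsumoto deduced that $\Gamma_A\cong\Gamma_B$ if and only if the Cuntz--Krieger algebras $\OA$ and $\OB$ of \cite{CK} are isomorphic. R{\o}rdam had shown that $\OA$ does not remember the sign of $\det(I-A)$ (\cite{Ro}). Matsumoto and Matui later showed that $\Gamma_A$ does remember it (\cite{MM}):
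\begin{equation}\label{eq:MM}
\Gamma_A\cong\Gamma_B\quad\Longleftrightarrow\quad
\OA\cong\OB\ \text{ and }\ \det(I-A)=\det(I-B).
\end{equation}
The sign is therefore exactly what separates the group from the $C^*$-algebra.

Matui proved that $\Gamma_A$ is finitely presented (\cite{Matui}). For the full $2$-shift it is Thompson's group $V$. In particular $\Gamma_A$ carries a word metric, and one may ask how much of \eqref{eq:MM} survives when isomorphisms are replaced by quasi-isometries. In this paper we show that the determinant condition disappears.

The quasi-isometries that we construct are compatible with the shift spaces. We call a quasi-isometry $q:\Gamma_A\to\Gamma_B$ {\it spatial} if there is a homeomorphism $h:X_A\to X_B$ such that the homeomorphisms
$$
q(\gamma)^{-1}\circ h\circ\gamma,\qquad\gamma\in\Gamma_A,
$$
are equicontinuous, and so are their inverses. For a group isomorphism, Matsumoto's theorem says that they can all be taken equal to $h$. Our main result is the following classification.

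\begin{thm}\label{thm:main}
Let $A,B$ be irreducible square matrices with nonnegative integer entries which are not permutation matrices. The following are equivalent:
\begin{enumerate}
\item There is a spatial quasi-isometry $\Gamma_A\to\Gamma_B$.
\item There is a spatial bi-Lipschitz bijection $\Gamma_A\to\Gamma_B$.
\item $K_0(\OA)\otimes\Z/p\cong K_0(\OB)\otimes\Z/p$ for every prime $p$.
\end{enumerate}
\end{thm}

Condition (iii) says that the kernels of $I-A$ and $I-B$ over $\Fp=\Z/p$ have equal dimensions. It involves no sign. Hence the Cuntz--Krieger algebra determines the geometry of the full group, although it does not determine the group.

\begin{cor}\label{cor:CK}
If $\OA$ and $\OB$ are stably isomorphic, then $\Gamma_A$ and $\Gamma_B$ are bi-Lipschitz equivalent.
\end{cor}

The basic example is the Cuntz splice of the full $2$-shift.

\begin{cor}\label{cor:splice}
Let
$$
A=\begin{bmatrix}1&1\\1&1\end{bmatrix},\qquad
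A_-=\begin{bmatrix}1&1&0&0\\1&1&1&0\\0&1&1&1\\0&0&1&1\end{bmatrix}.
$$
The finitely presented simple groups $\Gamma_A=V$ and $\Gamma_{A_-}$ are bi-Lipschitz equivalent, although they are not isomorphic.
\end{cor}

When the determinants differ, the shifts are not continuously orbit equivalent. Their full groups nevertheless have other actions which are.

\begin{cor}\label{cor:COE}
If $\OA$ and $\OB$ are stably isomorphic, then $\Gamma_A$ and $\Gamma_B$ admit continuously orbit equivalent free actions on the Cantor set.
\end{cor}

We do not prove that every quasi-isometry between these groups is spatial. Thus (iii) is shown to be necessary only for spatial quasi-isometries, and we leave open whether all the groups $\Gamma_A$ are quasi-isometric to one another.

The main difficulty in Theorem \ref{thm:main} is the change of sign. We describe $\Gamma_A$ by a rewriting system with one class of rules for each row of $A-I$. A class of rules can be modified, without changing the geometry, by boundedly many applications of the other classes. If all rules in the class are modified in the same way, this is an elementary row operation, which preserves the determinant. We instead let the modification depend on the individual rule, through a bounded integer weight. We construct a weight whose sum over a tree can always be raised by one, and always be lowered by one, by a bounded rearrangement at the root. With this weight, a single class of rules carries the relations of two rows at once. One of the two rows can then be reversed, after which the weight is removed.

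The weight is built from a recursive colouring with values in a Hilbert ball, driven by a Lipschitz map without approximate fixed points (\cite{BS}). This colouring is taken from the proof that Thompson's group $F$ is nonamenable (\cite{OpenAI}). There it is averaged over a F{\o}lner set. Here we need an exact conclusion at every single tree, and we obtain it by permuting subtrees. Our rewriting graphs are versions of the complexes of Stein and Farley (\cite{St}, \cite{Fa}; cf.\ \cite{GS}), and our use of Hall's theorem follows Whyte (\cite{Wh}).

The paper is organized as follows. In Section 2, spatial quasi-isometries are obtained from equivalences of rewriting systems. In Section 3, we show when a class of rules can be replaced by a prescribed one. In Section 4, the class of the unit is removed from the invariant. In Section 5, the weight is constructed, and in Section 6 it is used to change the sign of the determinant. In Section 7, prime powers in $K_0(\OA)$ are reduced to primes. In Section 8, condition (iii) is shown to be necessary. In Section 9, the main result and its corollaries are proved.

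\section{The continuous full groups and rewriting systems}

All matrices $A,B$ below are as in Theorem \ref{thm:main}. Let $A$ have size $N$, and let $A_i$ denote its $i$-th row. Consider the graph with $A(i,j)$ edges from $i$ to $j$. Let $X_A$ be the Cantor set of its right infinite paths, and $X_A^i$ the set of those starting at $i$. A finite path $\mu$ with terminal vertex $\tau(\mu)$ defines the cylinder set $U_\mu=\mu X_A^{\tau(\mu)}$. Every nonempty open set contains cylinder sets with any prescribed terminal vertex. Since every cycle has an exit, $\mu$ is determined by $U_\mu$ and $\tau(\mu)$.

A homeomorphism between clopen subsets of $X_A$ is a {\it cylinder map} if its domain is a finite disjoint union of cylinder sets $U_\mu$, on each of which it has the form $\mu z\mapsto\nu z$ with $\tau(\nu)=\tau(\mu)$. For a nonempty clopen set $Y\subset X_A$, let $\Gamma_{A,Y}$ be the group of cylinder maps from $Y$ onto $Y$. We put $\Gamma_A=\Gamma_{A,X_A}$. For matrices with entries in $\{0,1\}$ this is the group of \cite{MaFull}. The group $\Gamma_{A,Y}$ is finitely generated and nonamenable (\cite[Sections 4 and 6]{Matui}), and we give it a left invariant word metric.

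Let $e_1,\dots,e_N$ be the standard basis of $\Z^N$, and put
$$
H_A=\Z^N/\langle A_i-e_i\mid 1\le i\le N\rangle\cong K_0(\OA).
$$
Its order is $|\det(I-A)|$ if this number is nonzero, and it is infinite otherwise. The formula $[U_\mu]=e_{\tau(\mu)}$ defines an additive map from the clopen sets to $H_A$, which is invariant under cylinder maps. We will use the following theorem of Matsumoto, in the form given by Matui.

\begin{thm}[{\cite{MaPAMS}, \cite[Theorem 6.2]{Matui}}]\label{thm:known}
Let $Y\subset X_A$ and $Y'\subset X_B$ be nonempty clopen sets. Suppose that $\det(I-A)=\det(I-B)$ and that some isomorphism $H_A\to H_B$ takes $[Y]$ to $[Y']$. Then there is a homeomorphism $h:Y\to Y'$ with $h\Gamma_{A,Y}h^{-1}=\Gamma_{B,Y'}$.
\end{thm}

\noindent{\bf Definition.}
A quasi-isometry $q:\Gamma_{A,Y}\to\Gamma_{B,Y'}$ is {\it spatial} if there is a homeomorphism $h:Y\to Y'$ such that the maps $h_\gamma=q(\gamma)^{-1}h\gamma$ and their inverses are equicontinuous. Equivalently, for all clopen sets $U\subset Y$ and $U'\subset Y'$, the sets $h_\gamma(U)$ and $h_\gamma^{-1}(U')$ take only finitely many values as $\gamma$ varies. We write $(A,Y)\approx(B,Y')$ if such a $q$ exists.
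\medskip

Spatial quasi-isometries are closed under composition, bounded perturbation and coarse inversion. Hence $\approx$ is an equivalence relation.

Let $Y$ be a Cantor set, and let $\T$ be a set whose elements, called {\it terms}, have nonempty clopen {\it supports} $\supp t\subset Y$. A {\it family} is a finite set of terms with pairwise disjoint supports. Its support is the union of these. We identify $t$ with $\{t\}$.

\medskip\noindent{\bf Definition.}
A {\it rewriting system} $(\T,w)$ on $Y$ assigns to each term $t$ a family $w(t)$ with the same support, called the {\it rule} of $t$. We require that the sizes of the families $w(t)$, and those of the fibres of $w$, are bounded. A {\it move} on a family either {\it splits} a member $t$ into $w(t)$, or {\it merges} a subfamily $w(t)$ into $t$. For $S\subset\T$, it is an {\it $S$-move} if $t\in S$.
\medskip

Suppose that families $u,v$ depend on some parameters. We write $u\sim_S v$ if they are joined by a number of $S$-moves which is {\it bounded independently of the parameters}. We omit $S$ when $S=\T$. From a family of bounded size, only boundedly many families can be reached in a bounded number of moves.

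A {\it frame} is a family with support $Y$. The frames and the moves form a locally finite graph. The system is {\it connected} if this graph is connected and every clopen subset of $Y$ is the support of a family.

\medskip\noindent{\bf Definition.}
Systems $(\T,w)$ and $(\T',w')$ on $Y$ are {\it equivalent} if there are support preserving maps $\Phi$ from $\T$ to families in $\T'$, and $\Psi$ from $\T'$ to families in $\T$, with values of bounded size, such that
$$
\Phi(w(t))\sim\Phi(t),\quad\Psi(\Phi(t))\sim t,\quad
\Psi(w'(t'))\sim\Psi(t'),\quad\Phi(\Psi(t'))\sim t'
$$
for $t\in\T$ and $t'\in\T'$. Here $\Phi$ and $\Psi$ are extended to families by taking unions.
\medskip

This is an equivalence relation. The maps $\Phi,\Psi$ are Lipschitz on the graphs of frames, and connectedness is preserved. The next lemma gives the analogues of Tietze transformations.

\begin{lem}\label{lem:tietze}
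Let $(\T,w)$ be a rewriting system and $P\subset\T$.
\begin{enumerate}
\item If $w'=w$ outside $P$ and $w'(t)\sim_{\T\setminus P}w(t)$ for $t\in P$, then $(\T,w')$ is a rewriting system equivalent to $(\T,w)$.
\item If no term of $P$ is a member of any $w(t)$, then $(\T\setminus P,w)$ is equivalent to $(\T,w)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The families $w'(t)$ have bounded size. Each of them leaves only boundedly many possibilities for $w(t)$, so $w'$ has bounded fibres. The two systems have the same $(\T\setminus P)$-moves, so $t\sim w(t)\sim w'(t)$ holds in both. Take $\Phi$ and $\Psi$ to be the identity.

(ii) Put $\Phi(t)=w(t)$ for $t\in P$ and $\Phi(t)=t$ otherwise, and let $\Psi$ be the inclusion.
\end{proof}

Suppose that disjoint sets of terms $\T_1,\dots,\T_N$ are given. We call the elements of $\T_i$ terms of {\it sort} $i$. A {\it type} is a vector $a\in\Z^N$ with nonnegative entries. The type of a family counts its members of each sort. For each type $a$ we fix a list of {\it slots}, of which $a(i)$ have sort $i$. The slots of $A_i$ are identified with the edges leaving $i$. Let $\T(a)$ be the set of all tuples which fill the slots of $a$ with terms of the right sorts having pairwise disjoint supports. When speaking of supports and moves, we regard a tuple as a family.

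\medskip\noindent{\bf Definition.}
An {\it $A$-system} is a rewriting system with $\T=\T_1\sqcup\dots\sqcup\T_N$ whose rules are given by support preserving bijections $\rho_i:\T_i\to\T(A_i)$.
\medskip

For a nonempty clopen set $Y\subset X_A$, the {\it model} $\M(A,Y)$ is the following $A$-system. A term of sort $i$ is a cylinder map $t$ from $X_A^i$ onto a clopen subset of $Y$, and its support is its image. For a path $\mu$ starting at $i$, let $t\mu$ be the term $z\mapsto t(\mu z)$. We put $\rho_i(t)=(te)_e$, where $e$ runs over the edges leaving $i$. The terms $z\mapsto\nu z$ are called {\it standard}. For each $t$, the term $t\mu$ is standard whenever $\mu$ is long enough. Hence every frame can be split into the frame of all standard terms of some large length, and $\M(A,Y)$ is connected.

The group $\Gamma_{A,Y}$ acts on the graph of frames by composition. The stabilizers are finite, and two frames of the same type lie in the same orbit.

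\begin{lem}\label{lem:standard}
Suppose that a connected $B$-system on $Y$ has a frame $\{t_1,\dots,t_k\}$. Let $U_{\nu_1},\dots,U_{\nu_k}\subset X_B$ be disjoint cylinder sets such that $\tau(\nu_j)$ is the sort of $t_j$, and let $Y'$ be their union. Then the system is isomorphic to $\M(B,Y')$, with supports corresponding under a homeomorphism $Y'\to Y$.
\end{lem}
\begin{proof}
Put $t[\nu_j]=t_j$. Repeated splitting defines a term $t[\nu]$ of sort $\tau(\nu)$ for every path $\nu$ extending some $\nu_j$. The assignment $U_\nu\mapsto\supp t[\nu]$ is compatible with subdivision and has nonempty values. It therefore extends to an injective Boolean homomorphism $b$ from the clopen subsets of $Y'$ to those of $Y$.

Let $s$ be a term of $\M(B,Y')$ of sort $i$. For large $n$ and each path $\mu$ of length $n$ from $i$, we have $s(\mu z)=\nu_\mu z$, where $\nu_\mu$ extends some $\nu_j$. The terms $t[\nu_\mu]$ have disjoint supports. As the rules are bijections, there is a unique term $\Theta(s)$ of sort $i$ whose $n$-fold splitting has $t[\nu_\mu]$ in position $\mu$ for every $\mu$. It does not depend on $n$. The map $\Theta$ commutes with splitting, and $\supp\Theta(s)=b(\supp s)$.

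The sort and the support of $t[\nu]$ determine $\nu$, so $\Theta$ is injective. Its image is closed under splitting. It is closed under merging because $b$ is injective. By connectedness, the image contains every member of every frame. Every term lies in a frame, since the complement of its support is the support of a family. Thus $\Theta$ is bijective. It follows that $b$ is onto, and so $b$ is induced by a homeomorphism.
\end{proof}

\begin{prop}\label{prop:QI}
Suppose that $\M(A,Y)$ is equivalent to a $B$-system, and let $Y'\subset X_B$ be associated with any frame of that system as in Lemma \ref{lem:standard}. Then $(A,Y)\approx(B,Y')$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:standard}, we may identify $Y$ with $Y'$ and the $B$-system with $\M(B,Y')$. Let $\Phi,\Psi$ give the equivalence, and fix frames $o,o'$ of the two models. The frames $\Phi(\gamma o)$ have bounded size, so they lie in finitely many orbits. The same holds for $\Psi(\gamma'o')$. We may therefore choose maps $q$ and $\bar q$ between the groups such that
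$$
q(\gamma)o'\sim\Phi(\gamma o),\qquad\bar q(\gamma')o\sim\Psi(\gamma'o').
$$
Only finitely many group elements move $o$, or $o'$, by at most a given distance. Since $\Phi$ and $\Psi$ are Lipschitz, $q$ and $\bar q$ take adjacent group elements to elements at bounded distance. Hence they are Lipschitz. Also
$$
\bar q(q(\gamma))o\sim\Psi(\Phi(\gamma o))\sim\gamma o,
$$
so $\bar q\circ q$ is at bounded distance from the identity. So is $q\circ\bar q$. Thus $q$ is a quasi-isometry.

Let $U\subset Y$ be clopen, and take a frame $F$ of $\M(A,Y)$ such that $U$ is the support of a subfamily of $F$. Then $\Phi(\gamma F)\sim q(\gamma)o'$. Hence the frames $q(\gamma)^{-1}\Phi(\gamma F)$ lie in a finite set. The set $q(\gamma)^{-1}\gamma U$ is the support of a subfamily of such a frame, so it takes finitely many values. The same argument with $\Psi$ applies to $\gamma^{-1}q(\gamma)U$. Therefore $q$ is spatial.
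\end{proof}

\section{Replacement of rules}

In this section we show that a class of rules which covers a set of tuples up to bounded error can be replaced by one which covers it exactly once. We fix a rewriting system $(\T,w)$.

\medskip\noindent{\bf Definition.}
Let $S\subset\T$. A set $Q$ of terms, or of tuples, is {\it $S$-doubling} if there are injections $g_0,g_1:Q\to Q$ with disjoint images such that $g_0(u)\sim_Su\sim_Sg_1(u)$ for $u\in Q$.

\begin{lem}\label{lem:doubling}
Let $\T_1,\dots,\T_N$ be disjoint sets of terms, and let $a$ be a type with $a(i)\ge2$. Suppose that $\rho:\T_i\to\T(a)$ is a bijection with $\rho(t)\sim_St$. Then $\T_i$ is $S$-doubling.
\end{lem}
\begin{proof}
A {\it position} is a nonempty word in the slots of $a$ in which every letter, except possibly the last, has sort $i$. Its sort is that of its last letter. By iterating $\rho$, a term $t\in\T_i$ has a subterm at each position. Take two positions of the same sort, neither a prefix of the other. Exchanging the subterms at these positions is an involution of $\T_i$, realized by a bounded number of $S$-moves.

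Fix two slots of sort $i$. For each slot $k$ of $a$ and each $j\in\{0,1\}$, choose a word $v_{k,j}$ in these two slots which does not begin with $k$. We take all these words to be distinct and of the same length. Choose also a point $\xi(U)$ in each nonempty clopen set $U$.

Given $t\in\T_i$, let $k$ be the slot whose entry in $\rho(t)$ has $\xi(\supp t)$ in its support. Let $g_j(t)$ be obtained by exchanging the subterms at the positions $k$ and $v_{k,j}k$. The term $g_j(t)$ has the same support as $t$, and the chosen point now lies in its subterm at $v_{k,j}k$. Subterms at distinct positions of this form have disjoint supports. Hence $g_j(t)$ determines $k$ and $j$, and therefore $t$.
\end{proof}

We will apply $g_0,g_1$ in one slot of a tuple. Under the hypotheses of the lemma, a set $Q$ of tuples is thus $S$-doubling if the entry in some fixed slot lies in $\T_i$ and can be replaced, within $Q$, by any element of $\T_i$ with the same support.

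\begin{prop}[cf. \cite{Wh}]\label{prop:replace}
Let $P\subset\T$ and $S=\T\setminus P$. Let $Q$ be an $S$-doubling set of tuples of a fixed type. Suppose that there are maps $\alpha:P\to Q$ and $\beta:Q\to P$ with
$$
\alpha(t)\sim_Sw(t),\qquad w(\beta(u))\sim_Su.
$$
Then there is a bijection $\rho:P\to Q$ with $\rho(t)\sim_Sw(t)$. Replacing the rules on $P$ by $\rho$ gives an equivalent system.
\end{prop}
\begin{proof}
The maps $\alpha$ and $\beta$ have bounded fibres, say of size at most $2^m$. Composing the doubling maps $m$ times gives $2^m$ injections $G_1,\dots,G_{2^m}:Q\to Q$ with disjoint images and $G_j(u)\sim_Su$.

Number the elements of each fibre of $\alpha$, and send the $j$-th element $t$ to $G_j(\alpha(t))$. This is an injection $P\to Q$.

For $u\in Q$, consider the finite set $\{\beta(G_j(u))\mid1\le j\le2^m\}$. The union of these sets over any $k$ elements of $Q$ has at least $k$ elements. Hall's theorem for an arbitrary collection of finite sets gives an injection $Q\to P$ which selects one element from each.

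Both injections pair $t$ with $u$ only when $w(t)\sim_Su$. The Cantor--Bernstein construction gives a bijection which agrees at each point with the first injection or with the inverse of the second. The last assertion follows from Lemma \ref{lem:tietze}(i).
\end{proof}

\section{The class of the unit}

In this section we show that the $\approx$-class of $(A,Y)$ depends only on $H_A$ and $\det(I-A)$.

\begin{lem}\label{lem:unit}
If every entry of $A$ is at least $2$, then $(A,Y)\approx(A,Y')$ for all nonempty clopen sets $Y,Y'\subset X_A$.
\end{lem}
\begin{proof}
Every model has a frame whose type has positive entries. Suppose that $\M(A,Y)$ has a frame of type $a$ with $a(j)\ge2$. We construct an equivalent $A$-system with a frame of type $a-e_j$. By Proposition \ref{prop:QI}, repeating this reduces every $Y$ to the type $(1,\dots,1)$, which proves the lemma.

Fix $\xi\in Y$. The new terms of sort $i$ are of two kinds. The first are the old terms of sort $i$ whose supports miss $\xi$; they keep their rules. The second are the pairs $(t,x)$ of old terms with disjoint supports, of sorts $i$ and $j$, with $\xi\in\supp t$. The support of such a pair is $\supp t\cup\supp x$.

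For an old term $t$ with $\xi\in\supp t$, let $e$ be the edge with $\xi\in\supp te$. Let $e'$ be the first edge from $i$ to $j$ other than $e$. The rule of $(t,x)$ is obtained from $\rho_i(t)$ by putting $(te,te')$ in slot $e$ and $x$ in slot $e'$. This operation can be reversed, so the new rules define an $A$-system.

Let $\Phi$ and $\Psi$ fix the terms whose supports miss $\xi$. For the other terms put
$$
\Psi(t,x)=\{t,x\},\qquad
\Phi(t)=\{(te,te')\}\cup\{te''\mid e''\ne e,e'\}.
$$
The rule of $(t,x)$ is then $\Phi(t)\cup\{x\}=\Phi(\Psi(t,x))$, and $\Psi(\Phi(t))=\rho_i(t)$. Hence $\Psi$ takes each new move to one old move. Splitting $(te,te')$ takes $\Phi(t)$ to $\Phi(\rho_i(t))$. The systems are therefore equivalent.

In the given frame, pair the term whose support contains $\xi$ with another term of sort $j$. This gives a new frame of type $a-e_j$.
\end{proof}

We next introduce the matrices on which the constructions of Sections 6 and 7 are performed. Put $K=2D$, where $D\ge16$ is the absolute constant fixed in Section 5. Let $d\ge3$, and let $n_1\ge1$ and $n_2,\dots,n_d\ge-1$ be integers. We use the vertices $0,1,\dots,d$ and write $\one=e_0+\dots+e_d$. Define $A=A(n_1,\dots,n_d)$ by
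\begin{equation}\label{eq:normal}
A_0=e_0+n_1e_1,\qquad A_1=e_1+\one,\qquad
A_i=(1+n_i)e_i+K\one\quad(2\le i\le d).
\end{equation}
This matrix is nonnegative and irreducible, and it is not a permutation matrix. Subtracting multiples of the row $\one$ of $A-I$, we find
\begin{equation}\label{eq:invariants}
H_A\cong\bigoplus_{i=1}^d\Z/n_i\Z,\qquad\det(I-A)=(-1)^dn_1\cdots n_d,
\end{equation}
where $e_i$ generates the $i$-th summand. Taking $n_1=1$ and $n_d=\pm1$, we see that these matrices realize every pair $(H_B,\det(I-B))$.

\begin{prop}\label{prop:unit}
If $H_A\cong H_B$ and $\det(I-A)=\det(I-B)$, then $(A,Y)\approx(B,Y')$ for all nonempty clopen sets $Y\subset X_A$ and $Y'\subset X_B$.
\end{prop}
\begin{proof}
Take a matrix of the form \eqref{eq:normal} with the same invariants, and subtract $I$. Add twice row $1$ to row $0$, then add the new row $0$ to row $1$, and add $I$ again. The resulting matrix $C$ has the same invariants, and all its entries are at least $2$. Since $\one=0$ in $H_C$, every element of $H_C$ is represented by a positive vector, and hence by a nonempty clopen set. By Theorem \ref{thm:known}, we have $(A,Y)\approx(C,Z)$ and $(B,Y')\approx(C,Z')$ for suitable $Z,Z'$. Now apply Lemma \ref{lem:unit}.
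\end{proof}

From now on we omit the clopen sets and write $A\approx B$.

\section{Weights without local extrema}

This section is devoted to Proposition \ref{prop:weight}, on which the change of sign rests.

By a theorem of Benyamini and Sternfeld (\cite{BS}), there is a Lipschitz retraction of the closed unit ball of the real Hilbert space $\ell^2$ onto its unit sphere. Let $f$ be the negative of such a retraction, and let $L\ge1$ be a Lipschitz constant for $f$. Then $\|f(v)\|=1$ and $f(f(v))=-f(v)$ for all $v$ in the ball. Hence $2\le L\|f(v)-v\|$. Putting $\eta=2/(L(L+7))$, we have
\begin{equation}\label{eq:displace}
\|f(v)-v\|\ge(L+7)\eta\qquad(\|v\|\le1).
\end{equation}
We fix an integer $D\ge\max\{16,\,4L,\,5/\eta^2\}$.

Consider a model $\M(A,Y)$ and a vertex $i$ with $A(i,i)\ge2D$. In this section all terms have sort $i$. Choose disjoint sets $E_+,E_-$, each consisting of $D$ loops at $i$, and put $E=E_+\cup E_-$.

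\begin{lem}[cf. {\cite[Section 2]{OpenAI}}]\label{lem:state}
One can assign to every term $t$ unit vectors $c_\pm(t)\in\ell^2$, a number $\theta(t)\in[0,1)$ and an integer $r(t)\in[0,2D+1]$ such that
\begin{gather}
c_\pm(t)=f(m_\pm(t)),\qquad\text{where }\ m_\pm(t)=\frac1D\sum_{e\in E_\pm}c_\pm(te),\label{eq:colour}\\
r(t)+\theta(t)=1+\|m_+(t)\|^2-\|m_-(t)\|^2+\sum_{e\in E}\theta(te).\label{eq:weight}
\end{gather}
\end{lem}
\begin{proof}
Fix a unit vector $v_0$. For the standard term given by a path of length $n$, put $c_\pm=(-1)^nv_0$, $\theta=0$ and $r=1$. Both equations hold, because $f(v)=-v$ on the sphere.

For the other terms we use induction on the least $n$ such that $t\mu$ is standard for all paths $\mu$ of length $n$ from $i$. Equation \eqref{eq:colour} defines $c_\pm(t)$. The right side of \eqref{eq:weight} lies in $[0,2D+2)$, and we let $r(t)$ and $\theta(t)$ be its integer and fractional parts.
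\end{proof}

We call $(c_+(t),c_-(t),\theta(t))$ the {\it state} of $t$, and $r(t)$ its {\it weight}. The state and the weight of $t$ are determined by the states of the terms $te$, $e\in E$.

Let $\epsilon\in\{+,-\}$ and $e_*\in E_\epsilon$. Define sets of paths by
$$
\cB=(E_\epsilon\setminus\{e_*\})\cup e_*E_\epsilon,\qquad
\cN=\{\emptyset,e_*\}\cup\cB,\qquad\cL=\cB E_\epsilon,
$$
where $\emptyset$ is the empty path at $i$. Thus $|\cB|=2D-1$, the set $\cN$ is a tree with $2D+1$ vertices, and
$$
\cN E\setminus\cN=\cL\sqcup\cN E_{-\epsilon}.
$$
The cylinder sets of the paths in this last set are pairwise disjoint. For a permutation $\pi$ of $\cL$, define a term $t^\pi$ by $t^\pi(\nu z)=t(\pi(\nu)z)$ for $\nu\in\cL$, and $t^\pi=t$ elsewhere. Put
$$
R(t)=\sum_{\mu\in\cN}r(t\mu).
$$

\begin{prop}\label{prop:weight}
For every term $t$ and each sign $\epsilon$, there are $e_*\in E_\epsilon$ and a permutation $\pi$ of $\cL$ such that
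$$
R(t^\pi)=\begin{cases}R(t)-1&\text{if }\epsilon=+,\\R(t)+1&\text{if }\epsilon=-.\end{cases}
$$
\end{prop}

We fix $t$ and $\epsilon$, and write $c=c_\epsilon$ and $m=m_\epsilon$. We need two lemmas.

\begin{lem}\label{lem:variance}
One can choose $e_*\in E_\epsilon$ such that the mean $\bar m$ of the vectors $m(t\mu)$, $\mu\in\cB$, satisfies
$$
\sum_{\mu\in\cB}\|m(t\mu)-\bar m\|^2>\eta^2D.
$$
\end{lem}
\begin{proof}
Suppose that this fails for every choice of $e_*$. Write $\bar m_e$ for the mean belonging to the choice $e_*=e$, and put $u_e=m(te)$. By \eqref{eq:colour}, $u_e$ is the mean of the vectors $f(m(tee'))$, $e'\in E_\epsilon$. The Cauchy--Schwarz inequality gives
$$
\|u_e-f(\bar m_e)\|\le\frac LD\sum_{e'\in E_\epsilon}\|m(tee')-\bar m_e\|\le L\eta.
$$
By \eqref{eq:displace}, we obtain
\begin{equation}\label{eq:far}
\|u_e-\bar m_e\|\ge7\eta\qquad(e\in E_\epsilon).
\end{equation}

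On the other hand, for each $e$ there are at most $D/4$ loops $e'\in E_\epsilon\setminus\{e\}$ with $\|u_{e'}-\bar m_e\|>2\eta$. Fix $e''\in E_\epsilon$, and choose $e\ne e''$ with $\|u_e-\bar m_{e''}\|\le2\eta$. As $D-2>D/2$, there is a third loop $e'$ such that $u_{e'}$ is within $2\eta$ of both $\bar m_e$ and $\bar m_{e''}$. Then $\|u_e-\bar m_e\|\le6\eta$, contradicting \eqref{eq:far}.
\end{proof}

We fix $e_*$ as in Lemma \ref{lem:variance} and put
$$
F(\pi)=\sum_{\mu\in\cN}\|m(t^\pi\mu)\|^2.
$$

\begin{lem}\label{lem:descent}
\leavevmode
\begin{enumerate}
\item There is a permutation $\pi$ with $F(\pi)\le F(\id)-1$.
\item If $\pi$ and $\pi'$ differ by a transposition, then $|F(\pi)-F(\pi')|\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Choose $\pi$ uniformly at random. The unit vectors $c(t\nu)$, $\nu\in\cL$, have mean $\bar m$. For $\mu\in\cB$, the vector $m(t^\pi\mu)$ is the mean of $D$ of them, drawn without replacement. After subtracting $\bar m$, two distinct draws have nonpositive expected inner product, and each draw has expected squared norm at most $1$. Hence the expectation of $\|m(t^\pi\mu)\|^2$ is at most $\|\bar m\|^2+1/D$. Some $\pi$ therefore satisfies
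$$
\sum_{\mu\in\cB}\|m(t^\pi\mu)\|^2\le|\cB|\,\|\bar m\|^2+2.
$$
By Lemma \ref{lem:variance} and the choice of $D$,
$$
\sum_{\mu\in\cB}\|m(t\mu)\|^2=|\cB|\,\|\bar m\|^2+\sum_{\mu\in\cB}\|m(t\mu)-\bar m\|^2>|\cB|\,\|\bar m\|^2+5.
$$
The two remaining summands of $F$ lie in $[0,1]$. This proves (i).

(ii) A transposition changes $m(t^\pi\mu)$ for at most two paths $\mu\in\cB$, each by at most $2/D$. By \eqref{eq:colour}, it changes $m(t^\pi e_*)$ by at most $4L/D^2$, and $m(t^\pi)$ by at most $4L/D^2+4L^2/D^3$. Both bounds are at most $2/D$, since $D\ge4L$. Thus at most four summands of $F$ change, each by at most $4/D\le1/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weight}]
Sum \eqref{eq:weight} over the terms $t^\pi\mu$, $\mu\in\cN$. The numbers $\theta(t^\pi\mu)$ with $\mu\in\cN\setminus\{\emptyset\}$ occur once on each side and cancel. We obtain
$$
R(t^\pi)+\theta(t^\pi)=|\cN|+\epsilon F(\pi)
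-\epsilon\sum_{\mu\in\cN}\|m_{-\epsilon}(t^\pi\mu)\|^2
+\sum_{\nu\in\cN E\setminus\cN}\theta(t^\pi\nu).
$$
We have $t^\pi\nu=t\nu$ for $\nu\in\cN E_{-\epsilon}$, and the terms at $\cL$ are merely permuted. Hence the last two sums do not depend on $\pi$. It follows that
$$
R(t^\pi)=\lfloor\epsilon F(\pi)+C\rfloor
$$
for a real number $C$ independent of $\pi$.

Join the identity to the permutation of Lemma \ref{lem:descent}(i) by transpositions. By Lemma \ref{lem:descent}(ii), the integer $R(t^\pi)$ changes by at most $1$ at each step. In total it falls by at least $1$ if $\epsilon=+$, and rises by at least $1$ if $\epsilon=-$. It therefore takes the required value at some step.
\end{proof}

\section{The determinant condition}

In this section we change the sign of $\det(I-A)$.

\begin{prop}\label{prop:sign}
Let $A=A(n_1,\dots,n_{d-1},1)$ and $B=A(n_1,\dots,n_{d-1},-1)$. Then $\M(A,X_A)$ is equivalent to a $B$-system.
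\end{prop}
\begin{proof}
The matrices differ only in their last rows,
$$
A_d=2e_d+K\one,\qquad B_d=K\one.
$$
We keep the terms of $\M(A,X_A)$ and their sorts, and change only the rules of the sorts $2$ and $d$. The sorts $1,2,d$ are distinct, and the bijection $\rho_1:\T_1\to\T(e_1+\one)$ remains available throughout. Since $A(2,2)\ge K=2D$, Section 5 applies with $i=2$. States and weights always refer to the values assigned there. For a term $t$ of sort $2$, the notation $t\mu$ keeps its meaning in the model.

\smallskip
{\it Step 1: We insert the weight into the rules of sort $2$.}
Let $a$ be a type with $a(1),a(d)\ge1$, and take a tuple in $\T(a)$. Split its first entry of sort $d$. Among the new entries, use $K\one$ to perform $K$ successive merges with the first entry of sort $1$, following a fixed assignment of slots. Each of these operations is a bijection between full sets of tuples. We obtain a bijection
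$$
\iota:\T(a)\longrightarrow\T(a+e_d),
$$
which is realized by $K+1$ moves of sorts $1$ and $d$, and which leaves the entries of sort $2$ unchanged. By Lemma \ref{lem:tietze}(i), we may replace the rule of each $t\in\T_2$ by
$$
\rho_2'(t)=\iota^{r(t)}(\rho_2(t))\in\T(A_2+r(t)e_d).
$$
The entry of $\rho_2'(t)$ in a slot $e\in E$ is still $te$.

Conversely, let $u\in\T(A_2+ke_d)$, where $k$ is the weight determined by the states of the entries of $u$ in the slots $E$. Put $t=\rho_2^{-1}(\iota^{-k}(u))$. The terms $te$, $e\in E$, are these entries, so $r(t)=k$ and $\rho_2'(t)=u$. Thus $u$ can be merged by a new rule, whatever its other entries are.

\smallskip
{\it Step 2: The new rules of sort $2$ can release and absorb terms of sort $d$.}
We claim that the following hold in the new system.
\begin{itemize}
\item[(a)] For $t\in\T_2$, there are $t'\in\T_2$ and $x\in\T_d$ with $t\sim_{\T_2}\{t',x\}$.
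\item[(b)] For $t\in\T_2$ and $x\in\T_d$ with disjoint supports, there is $t'\in\T_2$ with $\{t,x\}\sim_{\T_2}t'$.
\end{itemize}
Apply Proposition \ref{prop:weight} to $t$, with $\epsilon=+$ for (a) and $\epsilon=-$ for (b). Split the $2D+1$ terms $t\mu$, $\mu\in\cN$, from the root downwards. The result consists of the terms $t\nu$, $\nu\in\cN E\setminus\cN$, together with a remainder of type
$$
|\cN|(A_2-2De_2)+R(t)e_d.
$$
For $\nu\in\cN E\setminus\cN$, put $t'_\nu=t^\pi\nu$. These are the same terms $t\nu$, permuted. Now construct $t'_\mu$ for $\mu\in\cN$ from the bottom upwards. Put $t'_{\mu e}$ in each slot $e\in E$. Fill the other slots of the type $A_2+r(t^\pi\mu)e_d$ with unused terms of the remainder, allowing $x$ as well in case (b). By induction $t'_{\mu e}$ has the same state as $t^\pi\mu e$. Hence Step 1 allows this tuple to be merged into a term $t'_\mu$, and $t'_\mu$ has the same state as $t^\pi\mu$.

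Altogether these merges use, besides the terms $t'_\nu$, a family of type
$$
|\cN|(A_2-2De_2)+R(t^\pi)e_d.
$$
In case (a), this leaves exactly one term of the remainder, of sort $d$. In case (b), it uses exactly the remainder and $x$. In both cases we put $t'=t'_\emptyset$. The number of moves is $2(2D+1)$, and the claim follows.

\smallskip
{\it Step 3: We replace the rules of sort $d$.}
Apply Proposition \ref{prop:replace} with $P=\T_d$ and $Q=\T(B_d)$. The set $Q$ is $\T_1$-doubling, by Lemma \ref{lem:doubling} for $\rho_1$. To define $\alpha(t)$, use (b) twice to absorb two entries of sort $d$ of $\rho_d(t)$ into an entry of sort $2$. To define $\beta(u)$, use (a) twice to turn $u$ into a tuple of type $A_d$, and apply $\rho_d^{-1}$. The required relations hold with moves of sort $2$ alone. We obtain an equivalent system whose rules of sort $d$ are given by a bijection
$$
\rho_d':\T_d\longrightarrow\T(K\one).
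$$

\smallskip
{\it Step 4: We remove the weight.}
Let $a(1)\ge1$, and take a tuple in $\T(a+e_d)$. Split its last entry of sort $d$ by $\rho_d'$. Merge all the new entries with the first entry of sort $1$, in $K$ steps as before. This gives a bijection
$$
\kappa:\T(a+e_d)\longrightarrow\T(a),
$$
which is realized by moves of sorts $1$ and $d$ in the present system, and which leaves the entries of sort $2$ unchanged. By Lemma \ref{lem:tietze}(i), we may replace $\rho_2'$ by
$$
\rho_2''(t)=\kappa^{r(t)}(\rho_2'(t))=\kappa^{r(t)}\iota^{r(t)}(\rho_2(t)).
$$
Consider the set of tuples in $\T(A_2)$ with prescribed entries in the slots $E$. On this set the weight has a constant value $k$, and $\kappa^k\iota^k$ permutes the set. Hence $\rho_2''$ is a bijection from $\T_2$ onto $\T(A_2)=\T(B_2)$. The resulting system is a $B$-system.
\end{proof}

\begin{thm}\label{thm:sign}
If $H_A\cong H_B$, then $A\approx B$.
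\end{thm}
\begin{proof}
The determinants agree up to sign. If they are equal, Proposition \ref{prop:unit} applies. Otherwise, by \eqref{eq:invariants} and Proposition \ref{prop:unit}, we may assume that $A$ and $B$ are the two matrices of Proposition \ref{prop:sign}, in some order. Then Proposition \ref{prop:QI} applies.
\end{proof}

\section{Prime powers}

In this section we show that a cyclic summand of order $n$ can be replaced by one of order $pn$, provided that the prime $p$ already divides $n$.

\begin{prop}\label{prop:power}
Let $p$ be a prime dividing $n\ge2$. Let $A=A(n,n_2,\dots,n_d)$ and $B=A(pn,n_2,\dots,n_d)$. Then $\M(A,X_A)$ is equivalent to a $B$-system. In particular $A\approx B$.
\end{prop}
\begin{proof}
The matrices differ only in the rows $A_0=e_0+ne_1$ and $B_0=e_0+pne_1$. The element $g=ne_1$ has order $p$ in $H_B$, and $H_A=H_B/\langle g\rangle$. The group $C(X_A,\Z)$ is free abelian. Hence the class map $U\mapsto[U]\in H_A$ lifts to an additive map $\lambda$ with values in $H_B$. For a term $t$ of sort $i$, define its {\it defect} $\df(t)\in\{0,\dots,p-1\}$ by
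$$
\lambda(\supp t)=e_i+\df(t)g.
$$
We call $t$ {\it pure} if its defect is zero. Let $\cP_i$ be the set of pure terms of sort $i$, and let $\cP(a)$ be the set of tuples in $\T(a)$ with pure entries. Modulo $p$, the defect of $t$ is the sum of the defects in $\rho_i(t)$ if $i\ge1$, and it is one more than this sum if $i=0$.

For each tuple in $\T(ne_1)$ whose defects have sum divisible by $p$, adjoin a new term having this tuple as its rule. We call the new terms {\it blocks}. By Lemma \ref{lem:tietze}(ii), the enlarged system is equivalent to the model. Each block $z$ has $\lambda(\supp z)=g$. Let $S_0$ consist of the blocks and the terms of sort $0$. The following two operations take boundedly many $S_0$-moves.

We can {\it push} a block $z$ onto a term $s$ of sort $0$ with disjoint support: split $z$ and merge the result with $s$. This raises the defect of the term of sort $0$ by $1$ modulo $p$.

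We can also {\it extract} a block from any term $s$ of sort $0$. Split $p$ times, to obtain one term of sort $0$ and $pn$ terms of sort $1$. Some $n$ of the latter have the same defect. Since $p$ divides $n$, they merge into a block. Merge the other $(p-1)n$ terms back. This lowers the defect by $1$ modulo $p$.

We now change the rules in five steps, each justified by Lemma \ref{lem:tietze}(i) or by Proposition \ref{prop:replace}.

\smallskip
{\it Step 1: Impure terms of sort $i\ge1$.}
For such a term $t$, extract $k=\df(t)$ blocks $z_1,\dots,z_k$ from an entry of sort $0$ of $\rho_i(t)$. The remaining tuple merges into a pure term $y$ of sort $i$. Give $t$ the new rule $\{y,z_1,\dots,z_k\}$. This uses only moves of $S_0$ and of pure terms, so it can be done for all these $t$ at once. In the new system we still have
\begin{equation}\label{eq:old}
\rho_i(t)\sim_{\T_i\cup S_0}t\qquad(t\in\T_i,\ i\ge1).
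\end{equation}

\smallskip
{\it Step 2: Pure terms of sort $i\ge1$.}
For $i=1,\dots,d$ in turn, apply Proposition \ref{prop:replace} with $P=\cP_i$ and $Q=\cP(A_i)$. Take $\beta=\rho_i^{-1}$. To define $\alpha(t)$, start from $\rho_i(t)$. Split its impure entries of nonzero sort by the rules of Step 1, and extract blocks from its entries of sort $0$ until they are pure. Then push all the blocks onto one entry of sort $0$. The resulting tuple has type $A_i$, and all its other entries are pure. Since the defects sum to zero modulo $p$, this entry is pure too. No $\cP_i$-move has been used.

For $i=1$, the doubling hypothesis follows from Lemma \ref{lem:doubling} for $\rho_2$ and from \eqref{eq:old}, because purity depends only on sort and support. We obtain a bijection $\rho_1':\cP_1\to\cP(A_1)$. For $i\ge2$, and in Steps 4 and 5, the doubling hypothesis follows from Lemma \ref{lem:doubling} for $\rho_1'$. The rules of the pure terms of nonzero sort are now bijections $\rho_i':\cP_i\to\cP(B_i)$.

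\smallskip
{\it Step 3: Terms of sort $0$.}
Let $\rho_0(t)=(s,x_1,\dots,x_n)$. Call $t$ {\it regular} if $(x_1,\dots,x_n)$ defines a block $z$. First give each regular $t$ the rule $\{s,z\}$. Every family consisting of a term of sort $0$ and a block is then the rule of a regular term.

If $t$ is not regular, split the impure $x_j$ and merge the resulting $n$ pure terms into a block. We obtain $s$ and a bounded, nonzero number of blocks. Merge all but one of these blocks successively with $s$, using regular terms. Take the result as the new rule of $t$.

Every term $t$ of sort $0$ now has a rule of the form $\{t^-,z\}$, where $z$ is a block and $\df(t^-)\equiv\df(t)-1$ modulo $p$. If $t$ is pure, we split $p-1$ further times, each time at an impure term of sort $0$. We take the resulting family $\{s,z_1,\dots,z_p\}$, in which $s\in\cP_0$, as the rule of $t$. Every family of this form is the rule of some pure term, namely of the term obtained by merging $z_1,\dots,z_p$ successively with $s$ through regular terms.

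\smallskip
{\it Step 4: Blocks.}
Apply Proposition \ref{prop:replace} with $P$ the set of blocks and $Q=\cP(ne_1)$. Each tuple in $Q$ defines a block, and this gives $\beta$. To define $\alpha(z)$, split the impure members of the rule of $z$. We obtain $n$ pure terms of sort $1$ and a number of blocks divisible by $p$. Split one of these pure terms by $\rho_1'$. Merge the blocks, $p$ at a time, with the resulting entry of sort $0$, using Step 3. This entry remains pure, so we can merge back by $\rho_1'$. The result is a tuple in $Q$, and no block has been split or formed. The rules of the blocks now form a bijection onto $\cP(ne_1)$.

\smallskip
{\it Step 5: Pure terms of sort $0$.}
Apply Proposition \ref{prop:replace} with $P=\cP_0$ and $Q=\cP(B_0)$. The map $\alpha$ splits the $p$ blocks in the rule of a term. For $\beta$, merge the $pn$ entries of sort $1$ into $p$ blocks, and choose a pure term whose rule is the resulting family. We obtain a bijection $\rho_0':\cP_0\to\cP(B_0)$.

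\smallskip
The impure terms of nonzero sort now occur in no rule, and we delete them by Lemma \ref{lem:tietze}(ii). In the same way we delete the terms of sort $0$ of defects $p-1,\dots,1$, in this order, and finally the blocks. The pure terms remain, and they form a $B$-system. The last assertion follows from Propositions \ref{prop:QI} and \ref{prop:unit}.
\end{proof}

\section{Invariant measures modulo a prime}

In this section we show that a spatial quasi-isometry preserves $\dim_{\Fp}H_A/pH_A$ for every prime $p$.

By a {\it measure} we mean a finitely additive $\Fp$-valued function on the clopen sets. Let $M_p(A)$ be the space of measures $m$ on $X_A$ for which $m(U_\mu)$ depends only on $\tau(\mu)$. These measures are $\Gamma_A$-invariant, and
$$
M_p(A)\cong\{v\in\Fp^N\mid Av=v\}\cong\operatorname{Hom}(H_A,\Fp).
$$
If $0\ne m\in M_p(A)$, then every nonempty open set contains a cylinder set of nonzero measure.

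\begin{lem}[cf. {\cite[Lemma 2.1]{MaFull}}]\label{lem:move}
Let $U_{\mu_1},\dots,U_{\mu_k}$ be disjoint cylinder sets which do not cover $X_A$, and let $O_1,\dots,O_k$ be nonempty open sets. There is $\gamma\in\Gamma_A$ with $\gamma(U_{\mu_j})\subset O_j$ for all $j$.
\end{lem}
\begin{proof}
Take a point $x$ outside the sets $U_{\mu_j}$. Choose disjoint cylinder sets $U_{\nu_j}\subset O_j\setminus\{x\}$ with $\tau(\nu_j)=\tau(\mu_j)$. In a neighbourhood of $x$ missing all these sets, choose disjoint cylinder sets $U_{\omega_j}$ with $\tau(\omega_j)=\tau(\mu_j)$. First exchange each $U_{\mu_j}$ with $U_{\omega_j}$, and then exchange each $U_{\omega_j}$ with $U_{\nu_j}$.
\end{proof}

Let $q:\Gamma_A\to\Gamma_B$ be a spatial quasi-isometry. We identify $X_A$ with $X_B$ by its homeomorphism $h$, and fix a nonzero $m\in M_p(B)$. A {\it bad pair} is a pair of disjoint cylinder sets $U_\mu,U_\nu$ of $X_A$ such that $\tau(\mu)=\tau(\nu)$ and $m(U_\mu)\ne m(U_\nu)$.

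\begin{lem}\label{lem:bad}
There is a bound on the number of bad pairs whose unions are pairwise disjoint.
\end{lem}
\begin{proof}
Take disjoint clopen sets $W_1,W_2$ of nonzero measure. The sets $\gamma^{-1}q(\gamma)W_1$ and $\gamma^{-1}q(\gamma)W_2$ take finitely many values. Hence there is a partition $X_A=C_0\sqcup\dots\sqcup C_k$ into nonempty clopen sets such that each of these sets is a union of members of the partition. Since $m(q(\gamma)W_l)=m(W_l)\ne0$ for $l=1,2$, we have
\begin{equation}\label{eq:two}
\#\{j\mid m(\gamma C_j)\ne0\}\ge2\qquad(\gamma\in\Gamma_A).
\end{equation}

Suppose that there are more than $k(p-1)$ disjoint bad pairs. Keep $k(p-1)$ of them, so that they do not cover $X_A$, and assign $p-1$ of them to each $j=1,\dots,k$. By Lemma \ref{lem:move}, there is $\gamma_0\in\Gamma_A$ such that $U_\mu\subset\gamma_0C_j$ and $U_\nu\subset\gamma_0C_0$ for every pair $(U_\mu,U_\nu)$ assigned to $j$.

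Composing $\gamma_0$ with the exchange of such a pair changes $m(\gamma_0C_j)$ by the nonzero element $m(U_\nu)-m(U_\mu)$. It does not affect the images of the other $C_l$ with $l\ge1$. These exchanges can be made independently. The subset sums of $p-1$ nonzero elements cover $\Fp$, because a nonempty proper subset of $\Fp$ is not invariant under a nonzero translation. We can therefore arrange that $m(\gamma C_j)=0$ for all $j\ge1$. This contradicts \eqref{eq:two}.
\end{proof}

\begin{prop}\label{prop:necessary}
If $A\approx B$, then $\dim M_p(A)=\dim M_p(B)$ for every prime $p$.
\end{prop}
\begin{proof}
Let $q$ and $m$ be as above. Let $Z$ be the set of points every neighbourhood of which contains a bad pair. By Lemma \ref{lem:bad}, $Z$ is finite.

A point $x\notin Z$ has a clopen neighbourhood $O_x$ containing no bad pair. Consider two cylinder sets of $X_A$ which are properly contained in $O_x$ and have the same terminal vertex. If they are disjoint, they have the same measure. If they are nested, we reach the same conclusion by comparing both with a third cylinder set in $O_x$ outside the larger one. Their measures thus define a vector $v$, and subdivision gives $Av=v$. Hence $m$ agrees on the clopen subsets of $O_x$ with some $m_x\in M_p(A)$.

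Suppose that $m_x\ne m_y$ for points $x,y\notin Z$, and take a vertex at which they differ. Small cylinder sets in $O_x$ and $O_y$ with this terminal vertex give arbitrarily many disjoint bad pairs, contrary to Lemma \ref{lem:bad}. Thus all the $m_x$ equal one measure $m'\in M_p(A)$. By compactness, $m=m'$ on every clopen set missing $Z$.

A nonzero element of $M_p(A)$ or of $M_p(B)$ cannot vanish on all clopen sets missing a finite set. Consequently $m'$ is the unique element of $M_p(A)$ which agrees with $m$ away from a finite set. The map $m\mapsto m'$, extended by $0\mapsto0$, is therefore linear and injective. Hence $\dim M_p(B)\le\dim M_p(A)$. The reverse inequality follows by symmetry.
\end{proof}

\section{Main result and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) $\Longrightarrow$ (iii): The space $M_p(A)$ is dual to $H_A/pH_A\cong K_0(\OA)\otimes\Z/p$. The assertion is therefore Proposition \ref{prop:necessary}.

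(iii) $\Longrightarrow$ (i): By Theorem \ref{thm:sign}, the $\approx$-class of $A$ depends only on the group $H_A$. Write $H_A$ as a direct sum of $\Z^s$ and nontrivial cyclic groups of prime power order. Let $k_p$ be the number of summands whose order is a power of $p$. By \eqref{eq:invariants} and Proposition \ref{prop:power}, the $\approx$-class does not change when a summand $\Z/p^{j+1}$ with $j\ge1$ is replaced by $\Z/p^j$. Hence it depends only on $s$ and the numbers $k_p$. We have
$$
\dim_{\Fp}H_A/pH_A=s+k_p,
$$
and $k_p=0$ for all but finitely many $p$. These dimensions therefore determine $s$ and all the $k_p$. Thus (iii) implies $A\approx B$.

(i) $\Longleftrightarrow$ (ii): By Whyte's theorem (\cite{Wh}), a quasi-isometry between finitely generated nonamenable groups is at bounded distance from a bi-Lipschitz bijection. A bounded perturbation of a spatial quasi-isometry is spatial. The converse is clear.
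\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CK}]
Stably isomorphic $C^*$-algebras have isomorphic $K_0$-groups, so condition (iii) of Theorem \ref{thm:main} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:splice}]
We have $\det(I-A)=-1$ and $\det(I-A_-)=1$, so $H_A=H_{A_-}=0$. The groups are bi-Lipschitz equivalent by Theorem \ref{thm:main}, and they are not isomorphic by \eqref{eq:MM}. By \cite[Section 6]{Matui}, every $\Gamma_B$ is finitely presented, and it is simple when $H_B=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:COE}]
Medynets, Sauer and Thom showed that bi-Lipschitz equivalent finitely generated groups admit continuously orbit equivalent free actions on the Cantor set (\cite{MST}). Combine this with Corollary \ref{cor:CK}.
\end{proof}

\end{document}
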